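\documentclass{amsart}
\usepackage{amssymb,esint,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Exc}{\operatorname{Exc}}

\begin{document}

\title[Harmonic maps in ergodic media]{Large scale regularity of harmonic maps into CAT(0) spaces under ergodicity alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large scale Lipschitz estimate and a Liouville theorem for energy minimizing maps from a uniformly elliptic random medium into an arbitrary CAT(0) space. The medium is only assumed to be stationary and ergodic, so no rate of homogenization is available. The constants and the minimal radius do not depend on the target. This extends the mean value property of Gloria, Neukamm and Otto \cite{GNO} to nonpositively curved targets, for which the homogenized problem has no uniform $C^{1,\alpha}$ estimate. The main idea is to linearize the squared distance between pairs of image points. The resulting errors are quadratic in the correctors, and their sum over all scales is finite by stationarity.
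\end{abstract}
\maketitle

\section{Introduction}

Consider maps $u$ from an open set $U\subset\R^d$, $d\ge2$, into a complete CAT(0) space $(Y,d_Y)$, and the energy
\begin{equation}\label{e.energy}
\int_U a(x):\pi_u(x)\,dx .
\end{equation}
Here $a$ is a symmetric uniformly elliptic matrix field and $\pi_u$ is the pull-back tensor of Korevaar and Schoen \cite{KS}. For a smooth target $(\pi_u)_{ij}=\langle\partial_iu,\partial_ju\rangle$. We write $|\nabla u|^2=\tr\pi_u$, and call $u$ \emph{$a$-harmonic} if it minimizes \eqref{e.energy} under compactly supported perturbations. For constant $a$ such maps are locally Lipschitz \cite{GS,KS}, and entire ones of sublinear growth are constant.

Suppose now that $a$ is random, stationary and ergodic. For $Y=\R$, Gloria, Neukamm and Otto \cite{GNO} proved that the Lipschitz estimate survives above an almost surely finite radius, with no mixing assumption at all. The question we study is whether this remains true for nonpositively curved targets.

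There are two natural lines of attack, and neither applies. The proof in \cite{GNO} tolerates a small fixed error at every scale because harmonic functions become flatter at a geometric rate. Harmonic maps into CAT(0) spaces have no such uniform rate, see Remark \ref{r.cone}. Alternatively one can compare with homogenized maps, whose mean energy on balls is monotone in the radius. This loses the homogenization error at each dyadic scale, so it needs these errors to be summable. In an ergodic medium they can decay arbitrarily slowly.

We show that the answer is nevertheless positive. Let $\Psi(x)=x+\phi(x)$ be the harmonic coordinates of the medium, and write $P[\xi]=\xi\cdot P\xi$ for a symmetric matrix $P$. We measure how far $u$ is from a flat map by
\[
\Exc(u,r)=\min_P\frac1{r^2}\fint_{B_r}\fint_{B_r}\Big|d_Y(u(x),u(y))^2-P[\Psi(x)-\Psi(y)]\Big|\,dx\,dy .
\]

\begin{theorem}\label{t.main}
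Let $a$ be a stationary and ergodic field of symmetric matrices with $\Lambda^{-1}\le a\le\Lambda$. There are a constant $C(d,\Lambda)$ and an almost surely finite radius $r_*(a)$ with the following property. For every complete CAT(0) space $Y$, every $R\ge r_*$, and every $a$-harmonic $u\in H^1(B_R;Y)$:
\begin{enumerate}[label=(\roman*)]
\item (Lipschitz estimate)
\[
\fint_{B_r}|\nabla u|^2\le C\fint_{B_R}|\nabla u|^2\quad\hbox{for all } r_*\le r\le R .
\]
\item (Summable excess)
\[
\sum_{k:\ r_*\le2^k\le R}\Exc(u,2^k)\le C\fint_{B_R}|\nabla u|^2 .
\]
\end{enumerate}
\end{theorem}

Part (i) gives the Liouville property. Part (ii) shows that a map of linear growth induces a unique flat pseudometric at infinity.

\begin{theorem}\label{t.liouville}
Let $a$ be as in Theorem \ref{t.main}. Almost surely the following holds for every complete CAT(0) space $Y$, every $p\in Y$, and every $a$-harmonic $u:\R^d\to Y$. Put
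\[
\ell=\liminf_{R\to\infty}\frac1{R^2}\fint_{B_R}d_Y(u,p)^2 .
\]
If $\ell=0$ then $u$ is constant. If $\ell<\infty$ then there is a matrix $P\ge0$ such that
\[
\lim_{R\to\infty}\frac1{R^2}\fint_{B_R}\fint_{B_R}\Big|d_Y(u(x),u(y))^2-P[x-y]\Big|\,dx\,dy=0 .
\]
\end{theorem}

\begin{remark}
Take for $Y$ the tree made of $k$ rays with a common endpoint. Then $a$-harmonic maps are the minimizers of
\[
\sum_{i=1}^k\int a\nabla u_i\cdot\nabla u_i\quad\hbox{subject to } u_i\ge0 \hbox{ and } u_iu_j=0\hbox{ for } i\ne j .
\]
These are the segregated states of \cite{CTV,CL}. Thus Theorem \ref{t.main} contains a Lipschitz estimate for this multi-phase free boundary problem in every ergodic medium, uniform in the number of phases.
\end{remark}

\begin{remark}\label{r.cone}
Part (ii) cannot be improved to a uniform power decay, even for $a=\id$. The conformal map from the plane onto the cone of angle $2\pi(1+\beta)$ is harmonic and homogeneous of degree $1+\beta$. Its excess is a positive multiple of $r^{2\beta}$, and $\beta>0$ is arbitrary.
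\end{remark}

\begin{remark}
For $Y=\R$ the solutions of linear growth are exactly the affine functions of $\Psi$ \cite{GNO}. We do not prove an exact classification of this kind. The last statement of Theorem \ref{t.liouville} is only asymptotic.
\end{remark}

\subsection{Summary of the paper}
Sections \ref{s.prelim} and \ref{s.linear} collect what we need about CAT(0) targets and about the scalar equation. Probability enters only in Section \ref{s.correctors}. The core of the paper is the deterministic Theorem \ref{t.det}. Section \ref{s.outline} derives it from a sequence of lemmas, which are proved in the rest of Section \ref{s.reg}. Theorems \ref{t.main} and \ref{t.liouville} are deduced in Section \ref{s.final}.

\subsection{Literature}
Large scale regularity in homogenization began with Avellaneda and Lin \cite{AL}. Armstrong and Smart \cite{AS} brought it to random media with a finite range of dependence, see also \cite{AKM}. Without quantitative ergodicity, the scalar theory is due to Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY}, who proved Liouville theorems on random graphs by an entropy method, and to Gloria, Neukamm and Otto \cite{GNO}. The latter is the closest earlier result to ours. One-phase and two-phase Bernoulli problems in periodic media are treated by Feldman \cite{F} and by Abedin and Feldman \cite{AF}.

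For harmonic maps, the sublinear Liouville theorem goes back to Cheng \cite{Cheng}. Lipschitz regularity with CAT(0) targets was proved on smooth domains in \cite{GS,KS}, on Alexandrov spaces by Zhang and Zhu \cite{ZZ}, and on RCD spaces by Gigli \cite{Gigli} and by Mondino and Semola \cite{MS}. Han and Wang \cite{HW} recently bounded the gradient of Sobolev maps on RCD spaces by a potential of their energy gaps. These results use a lower curvature bound on the domain. For measurable coefficients one has H\"older continuity, by Jost \cite{Jost} and Lin \cite{Lin}. In a periodic medium one can compare $u$ with its lattice translates, as in \cite{KS}. A random medium has no such symmetry, and we know of no earlier version of Theorem \ref{t.main} even for the hyperbolic plane or the tripod.

Several of our tools are borrowed. The distance between pairs of image points is a basic object in \cite{ZZ,Gigli,MS}. The use of Reshetnyak's inequality as a Cauchy--Schwarz inequality is the quasilinearization of Berg and Nikolaev \cite{BN}. Mollification by barycenters appears in \cite{KS2}. The matrices of Section \ref{s.coarse} are weighted versions of the subadditive quantities of \cite{AS,AKM}. Lemma \ref{l.square} is a stationary analogue of Dorronsoro's square function estimate \cite{Dor}.

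\section{Known results and preliminaries}\label{s.prelim}

\subsection{Notation and standing hypotheses}
The field $a$ is measurable and symmetric with $\Lambda^{-1}\le a\le\Lambda$, and $L=\nabla\cdot(a\nabla\,\cdot\,)$. We assume that the homogenized matrix is the identity. This is arranged by a linear change of variables, which affects the main theorems only through the constants.
\begin{itemize}
\item Constants $C,c>0$ depend only on $d$ and $\Lambda$ unless otherwise indicated. We call them universal.
\item $B_r$ is the ball of radius $r$ about the origin, and $B_r^2=B_r\times B_r$.
\item $\rho$ is a fixed radial probability density, positive exactly on $B_1$, with $\sqrt\rho$ smooth. We put $\rho_r=r^{-d}\rho(\cdot/r)$ and $\rho_{r,z}=\rho_r(\cdot-z)$.
\item The positive and negative parts of $g$ are $g_\pm\ge0$.
\end{itemize}

\subsection{Inequalities in CAT(0) spaces}
We use two facts, both found in \cite{Sturm}. The first is Reshetnyak's inequality
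\begin{equation}\label{e.quad}
d_Y(p,q')^2+d_Y(p',q)^2-d_Y(p,q)^2-d_Y(p',q')^2\le2\,d_Y(p,p')\,d_Y(q,q').
\end{equation}
It shows that $d_Y(\cdot,q)^2-d_Y(\cdot,q')^2$ is $2d_Y(q,q')$-Lipschitz. It also implies the \emph{quadrilateral inequality}: the sum of the squared diagonals of a quadrilateral is at most the sum of its squared sides.

The second is that a probability measure $\nu$ with separable support and finite second moment has a barycenter $b$, which satisfies
\begin{equation}\label{e.var}
d_Y(b,p)^2\le\int d_Y(q,p)^2\,d\nu(q)-\int d_Y(q,b)^2\,d\nu(q)\quad\hbox{for all }p\in Y.
\end{equation}

\subsection{Sobolev maps and minimizers}
We refer to \cite[Sections 1.9, 2.3, 2.4]{KS}. Maps have separable range. For $u\in H^1(U;Y)$, the tensor $\pi_u$ is an integrable field of nonnegative symmetric matrices. For each $\xi$, the map $s\mapsto u(x+s\xi)$ is absolutely continuous on almost every line, with speed $\pi_u[\xi]^{1/2}$. Put $e_u=a:\pi_u$. If $F$ is a $1$-Lipschitz map from the range of $u$ to a Euclidean space, it follows that $F\circ u\in H^1$ and
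\begin{equation}\label{e.comp}
\sum_ia[\nabla(F_i\circ u)]\le e_u .
\end{equation}
Integration along segments gives the Poincar\'e inequality
\begin{equation}\label{e.poinc}
\fint_{B_r}\fint_{B_r}d_Y(u(x),u(y))^2\le Cr^2\fint_{B_r}e_u .
\end{equation}
If $u$ is locally Lipschitz then, at almost every $x$, we have $d_Y(u(x+s\xi),u(x))/|s|\to\pi_u(x)[\xi]^{1/2}$ as $s\to0$ for every $\xi$, see \cite{Kir}.

Let $u$ be $a$-harmonic and $p\in Y$. Then $d_Y(u,p)$ is a subsolution of $L$, hence locally bounded, and
\begin{equation}\label{e.sub}
L\,d_Y(u,p)^2\ge2e_u .
\end{equation}
These standard facts \cite{GS,KS,Jost} are proved by moving $u$ along geodesics toward $p$. The comparison of pull-back tensors is pointwise, so no regularity of $a$ is needed. Testing \eqref{e.sub} with the square of a cutoff gives the Caccioppoli inequality
\begin{equation}\label{e.cacc}
\fint_{B_{R/2}}e_u\le\frac C{R^2}\fint_{B_R}d_Y(u,p)^2 .
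\end{equation}

\section{Results from the linear theory of homogenization}\label{s.linear}

\subsection{Correctors and a square function estimate}\label{s.correctors}
An \emph{extended corrector} is a field $\chi=(\phi,\sigma)\in H^1_{loc}$, with $\sigma_1,\dots,\sigma_d$ skew-symmetric matrices, such that $\Psi=x+\phi$ satisfies
\[
q_j:=a\nabla\Psi_j=e_j+\nabla\cdot\sigma_j,\qquad(\nabla\cdot\sigma_j)_i=\sum_k\partial_k\sigma_{jik}.
\]
In particular $L\Psi_j=0$. The matrix $\nabla\Psi$ has rows $\nabla\Psi_j$, and we put $A=\nabla\Psi\,a\,\nabla\Psi^T$. The usual measure of sublinearity is
\[
\delta(r)^2=\frac1{r^2}\fint_{B_r}\Big|\chi-\fint_{B_r}\chi\Big|^2 .
\]

\begin{theorem}[{\cite[Lemma 1 and proof of Corollary 1]{GNO}}]\label{t.GNO}
A stationary ergodic field $a$ almost surely has an extended corrector. The field $\nabla\chi$ is stationary with $\E|\nabla\chi|^2\le C$, and $\delta(r)\to0$ almost surely as $r\to\infty$.
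\end{theorem}

Nothing more can be said about the decay of $\delta$. The situation improves once we remove the local slope of $\chi$. For $0<h\le2$ put
\begin{gather*}
\hat\chi_r(x)=\chi(x)-\Big(\int\rho_r\nabla\chi\Big)x,\\
\tau_h(r)=\frac1{r^d(hr)^{d+2}}\iint_{B_r^2\cap\{|x-y|<hr\}}|\hat\chi_r(x)-\hat\chi_r(y)|^2,\qquad
\tau(r)=\sum_{j\ge0}\frac{\tau_{2^{1-j}}(r)}{(1+j)^3}.
\end{gather*}

\begin{lemma}\label{l.square}
In the setting of Theorem \ref{t.GNO} we have $\sum_{k\ge0}\E\,\tau(2^k)\le C$.
\end{lemma}

\begin{proof}
Let $m$ be the sum of the spectral measures of the components of $\nabla\chi$. Its mass is $\E|\nabla\chi|^2$. For $|x|<r$ and $|\zeta|<hr$,
\[
\E|\hat\chi_r(x+\zeta)-\hat\chi_r(x)|^2\le|\zeta|^2\int\Big|\int_0^1e^{i\kappa\cdot(x+s\zeta)}ds-\int\rho_r(y)e^{i\kappa\cdot y}dy\Big|^2dm(\kappa).
\]
The difference inside the modulus is at most $C\min\{1,r|\kappa|\}$. It is also at most $C\min\{1,|\kappa\cdot\zeta|^{-1}\}+C\min\{1,(r|\kappa|)^{-1}\}$. Averaging over $\zeta\in B_{hr}$ gives
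\[
\E\,\tau_h(r)\le C\int\min\big\{r|\kappa|,\,1,\,(hr|\kappa|)^{-1}\big\}\,dm(\kappa).
\]
The sum of the integrand over dyadic $r$ is at most $C(1+|\log h|)$. Take $h=2^{1-j}$ and sum in $j$.
\end{proof}

For the rest of this section we work at the scale $r=1$ and drop it from the notation. We assume $\delta\le\delta_0$, a small universal constant, and normalize $\chi$ to have mean zero on $B_1$. With $\hat\chi=(\hat\phi,\hat\sigma)$ we have
\[
\Psi=Mx+\hat\phi,\qquad q_j=Qe_j+\nabla\cdot\hat\sigma_j,\qquad|M-\id|+|Q-\id|\le C\delta
\]
for constant matrices $M$ and $Q$. From the definitions,
\begin{equation}\label{e.tauh}
\int_{B_1}|\hat\chi|^2\le C\min\{\tau,\delta^2\},\qquad\tau_h\le C(1+|\log h|)^3\tau .
\end{equation}
Since $A_{ij}-\delta_{ij}=(\nabla\cdot\sigma_j)_i+\nabla\cdot(\phi_iq_j)$, the Caccioppoli inequality for $\Psi$ gives
\begin{equation}\label{e.Aweak}
\Big|\int\eta\,(A-\id)\Big|\le C(\eta)\,\delta\quad\hbox{for }\eta\in C_c^\infty(B_1).
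\end{equation}
Finally, $\Psi$ is $C\delta$-close to $x$ in $L^2(B_1)$. Hence every symmetric $P$ satisfies
\begin{equation}\label{e.nondeg}
|P|\le C\iint_{B_{1/8}^2}\big|P[\Psi(x)-\Psi(y)]\big| .
\end{equation}

\subsection{Equations with measure data}
The next lemma is standard. We recall the proof in Appendix \ref{s.app}.

\begin{lemma}\label{l.measure}
Let $0<s<s'\le1$.
\begin{enumerate}[label=(\roman*)]
\item If $g\in H^1(B_{s'})$ and $Lg=\nu$ is a measure, then
\[
|\nu|(B_s)+\int_{B_s}|\nabla g|(1+|\nabla\Psi|)\le C(s,s')\big(\|g\|_{L^1(B_{s'})}+\nu_-(B_{s'})\big).
\]
The bound on $|\nu|(B_s)$ does not require $\delta\le\delta_0$.
\item Let $a_n$ be fields with $\delta_n\to0$, and let $g_n\in H^1(B_s)$ converge to $g$ in $L^1(B_s)$. If the measures $L_ng_n$ have bounded mass and converge weakly to $\nu$, then $\Delta g=\nu$ in $B_s$.
\end{enumerate}
\end{lemma}

\subsection{Coarse grained matrices}\label{s.coarse}
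For $B_\ep(z)\subset B_1$ define a symmetric matrix $S(z)$, with $\Lambda^{-1}\le S(z)\le\Lambda$, by
\begin{equation}\label{e.S}
S(z)[\xi]=\inf\Big\{\int\rho_{\ep,z}\,a[\nabla g]:\ g\in H^1(B_\ep(z)),\ \int\rho_{\ep,z}\nabla g=\xi\Big\}.
\end{equation}
Also put
\[
M(z)=\int\rho_{\ep,z}\nabla\Psi,\qquad\vartheta(z)=\frac1{\ep^2}\fint_{B_\ep(z)}\Big|\hat\chi-\fint_{B_\ep(z)}\hat\chi\Big|^2 .
\]
Note that $\int_{B_{1-\ep}}\vartheta\le C\tau_{2\ep}$ and $\vartheta\le C(\ep)\delta^2$.

\begin{lemma}\label{l.S}
We have
\[
|M(z)-M|^2+|S(z)-QM^{-T}|^2+\Big|\int\rho_{\ep,z}A-M(z)S(z)M(z)^T\Big|\le C\vartheta(z).
\]
\end{lemma}

\begin{proof}
The first term is bounded by an integration by parts. For the others, give the gradients the inner product $\langle G,G'\rangle=\int\rho_{\ep,z}\,aG\cdot G'$ and take the completion. Write $\bar G=\int\rho_{\ep,z}G$. Since $\hat\sigma_j$ is skew and $|\nabla\rho|^2\le C\rho$, an integration by parts gives
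\begin{equation}\label{e.flux}
|\langle\nabla\Psi_j,G\rangle-Qe_j\cdot\bar G|\le C\vartheta(z)^{1/2}\|G\| .
\end{equation}
Let $G_\xi$ be the minimizer in \eqref{e.S}. It is orthogonal to every $G$ with $\bar G=0$, so $\langle G_\xi,G\rangle=\xi\cdot S(z)\bar G$ for all $G$. Taking $G=G_\xi$ in \eqref{e.flux} gives $|S(z)M(z)^T-Q|\le C\vartheta(z)^{1/2}$. This bounds the second term.

Now take $G=\nabla\Psi_j-G_\xi$ with $\xi=M(z)^Te_j$. Then $\bar G=0$ and $\|G\|^2=\langle\nabla\Psi_j,G\rangle$, so $\|G\|^2\le C\vartheta(z)$. The matrix in the third term is the Gram matrix of these $d$ fields $G$.
\end{proof}

\section{Regularity theory of $a$-harmonic maps}\label{s.reg}

This section is deterministic. Its purpose is the following result.

\begin{theorem}\label{t.det}
There is a universal $\delta_0>0$ with the following property. Suppose that $a$ has an extended corrector and that, for some $r_*>0$,
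\[
\sup_{2^k\ge r_*}\delta(2^k)\le\delta_0\quad\hbox{and}\quad\sum_{2^k\ge r_*}\tau(2^k)\le1 .
\]
Then conclusions (i) and (ii) of Theorem \ref{t.main} hold.
\end{theorem}

\subsection{Outline of the arguments}\label{s.outline}
We give the proof of Theorem \ref{t.det} in seven steps. The statements made along the way are proved in the subsections that follow.

\medskip
{\bf Step 1.} (The excess) Let $u$ be $a$-harmonic in $B_{2r}$, and let $P$ be a symmetric matrix, not necessarily nonnegative. Put
\begin{gather*}
D(x,y)=d_Y(u(x),u(y))^2,\qquad W(x,y)=D(x,y)-P[\Psi(x)-\Psi(y)],\\
f=e_u-A:P,\qquad\mu_y=L\,D(\cdot,y)-2e_u .
\end{gather*}
By \eqref{e.sub}, $\mu_y$ is a nonnegative measure. It vanishes when $Y$ is a Hilbert space, and so it records the curvature seen by $u$. Since $L\Psi=0$,
\begin{equation}\label{e.W}
L\,W(\cdot,y)=2f+\mu_y .
\end{equation}
The quantity we iterate is
\[
X_r(P)=\frac1{r^{2d+2}}\iint_{B_r^2}|W|+\frac1{r^{2d}}\int_{B_r}\mu_y(B_r)\,dy .
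\]

Replacing $a,\chi,u,d_Y$ by $a(r\,\cdot),r^{-1}\chi(r\,\cdot),u(r\,\cdot),r^{-1}d_Y$ reduces matters to $r=1$. In Steps 2 to 6 we take $r=1$ and $\delta\le\delta_0$, and we write
\[
H=X_1(P)+|P|\tau .
\]

One principle is used repeatedly. We apply to $D$ a metric inequality which is an equality for affine maps of $x$. For the model $P[\Psi(x)-\Psi(y)]$ the two sides then differ by a quadratic expression in $\hat\phi$. Subtracting gives the same inequality for $W$, with an error of order $|P|\tau$ rather than $|P|\delta$.

\medskip
{\bf Step 2.} (Bounds linear in the excess) The first lemma provides compactness after division by $H$. It also bounds $W$ from below near the diagonal.

\begin{lemma}\label{l.apriori}
We have
\[
\int_{B_{3/4}}|f|+\iint_{B_{3/4}^2}|\nabla W|\le CH .
\]
For every $\zeta\in\R^d$, with integrals over the $x$ such that $x,x+\zeta\in B_{3/4}$,
\begin{equation}\label{e.lower}
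\int W_-(x,x+\zeta)\,dx\le C|\zeta|^2H+C|P|\int|\hat\phi(x+\zeta)-\hat\phi(x)|^2dx .
\end{equation}
\end{lemma}

{\bf Step 3.} (Coarse graining by barycenters) To bound $W$ from above we must control distances by the energy, with the homogenized constant. The following inequality has no error term and does not use minimality.

\begin{lemma}\label{l.bary}
For $z\in B_{1-\ep}$ let $b(z)$ be the barycenter of the image of $\rho_{\ep,z}\,dx$ under $u$. Then $b$ is locally Lipschitz, and for almost every $z$
\[
S(z):\pi_b(z)\le\int\rho_{\ep,z}\,e_u .
\]
\end{lemma}

{\bf Step 4.} (A sharp Poincar\'e inequality) We integrate Lemma \ref{l.bary} along chords of balls. For a unit vector $\xi$ let
\[
B_h^\xi=\{v\in B_h:v\cdot\xi>0\},\qquad v^*=v-2(v\cdot\xi)\xi,\qquad k_h(z)=(h^2-|z|^2)_+ .
\]
Averages in $\xi$ are over the unit sphere. The size of $W$ near the diagonal is measured by
\[
Z_h(s)=\frac1{h^{d+2}}\iint_{B_s^2\cap\{|x-y|<h\}}|W| .
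\]

\begin{lemma}\label{l.chord}
Let $0<t\le\frac18$ and $s+2h\le1$. Let $0\le\eta\le1$ vanish outside $B_s$. Write $x_+=x+v+th\xi$ and $x_-=x+v^*-th\xi$. There is a weight $\omega(x,v,\xi)$, with $c\le\omega\le C$ and $|\omega-1|\le C(th)\,\delta$, such that
\begin{multline}\label{e.chord}
\fint\int_{B_h^\xi}\int\eta(x)\,\frac{v\cdot\xi}{v\cdot\xi+th}\,\omega\,W(x_-,x_+)\,dx\,dv\,d\xi\\
\le\frac1d\int(\eta*k_h*\rho_{th})\,f+Ch^{d+2}\big(t\,Z_{2th}(s+2h)+|P|\tau_{2th}\big).
\end{multline}
Here $C(th)$ denotes a constant which depends also on the product $th$.
\end{lemma}

The error involves $W$ at the smaller scale $th$, but it carries the small factor $t$. An iteration toward scale zero therefore absorbs it.

\begin{corollary}\label{c.diag}
For $0<h\le\frac1{24}$ we have $Z_h(\frac12)\le CH+C|\log h|^3|P|\tau$.
\end{corollary}

{\bf Step 5.} (The linearized problem) After division by the excess, and in the limit $\delta\to0$, the target disappears. What remains is a system of linear inequalities. For that system, whatever excess survives at a small scale is paid for by a drop of the energy.

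\begin{lemma}\label{l.limit}
Let $W\in L^1(B_{1/2}^2)$ be symmetric, let $f$ be a measure on $B_{1/2}$, and let $\mu\ge0$ be a measure on $B_{1/2}^2$. Assume:
\begin{enumerate}[label=(\alph*)]
\item $\Delta_xW=2f(x)+\mu$.
\item Almost everywhere,
\begin{multline*}
W(x,y+\zeta)+W(x+\zeta,y)-W(x,y)-W(x+\zeta,y+\zeta)\\ \le W(x,x+\zeta)+W(y,y+\zeta).
\end{multline*}
\item Almost everywhere, $W(x,x+2\zeta)\le2W(x,x+\zeta)+2W(x+\zeta,x+2\zeta)$.
\item $Z_h(\frac12)\le K$ for $0<h\le\frac1{24}$.
\item For $0\le\eta\in C_c^\infty(B_{1/2})$ and all sufficiently small $h$,
\[
\fint\int_{B_h^\xi}\int\eta(x)W(x+v^*,x+v)\,dx\,dv\,d\xi\le\frac1d\int\eta*k_h\,df .
\]
\end{enumerate}
Let $0<\theta\le2^{-8}$. Then $\mathcal G:=\int(\rho_{1/4}-\rho_{\theta/4})\,df\ge0$, and there is a symmetric matrix $P^*$ with
\[
\frac1{\theta^{2d+2}}\iint_{B_\theta^2}\big|W-P^*[x-y]\big|+\frac1{\theta^{2d}}\,\mu\big(\overline{B_\theta^2}\big)\le C_1(\theta+\mathcal G),
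\]
where $C_1\ge1$ depends only on $d$ and $K$.
\end{lemma}

{\bf Step 6.} (One step improvement) Lemma \ref{l.limit} suggests adding a small multiple of the excess to the energy. Define
\[
\cL_r(P)=\tr P+\int\rho_{r/4}\,(e_u-A:P)+\gamma X_r(P).
\]

\begin{proposition}\label{p.step}
There are universal $\gamma,\delta_0,\theta\in(0,1]$ and $C$, with $\theta$ a negative power of $2$, such that the following holds. If $\delta\le\delta_0$ and $u$ is $a$-harmonic in $B_2$, then for every symmetric $P$ there is a symmetric $P'$ with
\[
\cL_\theta(P')+\tfrac\gamma2X_1(P)\le\cL_1(P)+C|P|\tau .
\]
\end{proposition}

{\bf Step 7.} (Iteration) By \eqref{e.nondeg} and \eqref{e.poinc} we have $|P|\le C\fint_{B_{1/8}}e_u+CX_1(P)$. By \eqref{e.Aweak} we have $\cL_1(P)\ge\int\rho_{1/4}e_u+\gamma X_1(P)-C\delta|P|$. Decreasing $\delta_0$ and rescaling, we obtain
\begin{equation}\label{e.coercive}
\cL_r(P)\ge c\Big(|P|+X_r(P)+\fint_{B_{r/8}}e_u\Big)\quad\hbox{whenever }\delta(r)\le\delta_0 .
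\end{equation}

Let $r_0\in(R/4,R/2]$ be a power of $2$. If $r_0<r_*$, then (i) is trivial and (ii) follows from \eqref{e.poinc}. Otherwise put $r_j=\theta^jr_0$, and let $J$ be the last index with $r_J\ge r_*$. Start with $P_0=0$. The mass bound of Lemma \ref{l.measure}(i), applied to $D(\cdot,y)$ in $B_{2r_0}$, and \eqref{e.poinc} give
\[
\cL_{r_0}(0)\le C\fint_{B_R}e_u .
\]
Proposition \ref{p.step} and \eqref{e.coercive} produce matrices $P_j$ with
\[
\cL_{r_{j+1}}(P_{j+1})+\tfrac\gamma2X_{r_j}(P_j)\le(1+C\tau(r_j))\,\cL_{r_j}(P_j)\quad\hbox{for }0\le j<J .
\]
Since $\sum_{j<J}\tau(r_j)\le1$, this and \eqref{e.coercive} give
\[
\max_{j\le J}\fint_{B_{r_j/8}}e_u+\sum_{j\le J}X_{r_j}(P_j)\le C\fint_{B_R}e_u .
\]
Each $B_r$ with $r_*\le r\le R$ lies in one of the balls $B_R$ or $B_{r_j/8}$ of comparable radius. This proves (i). For (ii), use $\Exc(u,r)\le CX_{r_j}(P_j)$ when $\theta r_j<r\le r_j$, and use \eqref{e.poinc} when $r>r_0$. \qed

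\subsection{Proof of Lemma \ref{l.apriori}}
Let $\bar W(x)=\fint_{B_1}W(x,y)\,dy$. The term $f$ cancels when \eqref{e.W} is applied to $W(\cdot,y)-\bar W$. Lemma \ref{l.measure}(i) therefore gives
\begin{equation}\label{e.g}
\int_{B_{7/8}}g\,(1+|\nabla\Psi|)\le CH,\quad\hbox{where } g(x)=\int_{B_1}|\nabla_x(W(x,y)-\bar W(x))|\,dy .
\end{equation}

Next we claim that
\begin{equation}\label{e.fixedxi}
\int_{B_{1/4}}W(y,y+\xi)\,dy\le CH\quad\hbox{for every $\xi$ with }|\xi|=\tfrac14 .
\end{equation}
Apply the quadrilateral inequality with the diagonals $(y,y+\xi)$ and $(z_+,z_-)$, where $z_\pm=y+\xi/2\pm z$. For the model, the sides minus the diagonals equal
\[
P[\hat\phi(y)+\hat\phi(y+\xi)-\hat\phi(z_+)-\hat\phi(z_-)] .
\]
So $W(y,y+\xi)$ is at most this term plus the sum of $|W|$ over the other five pairs. Average over $y,z\in B_{1/4}$. Each of the five pairs has a bounded density on $B_1^2$, and \eqref{e.fixedxi} follows from \eqref{e.tauh}.

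By \eqref{e.quad} and Young's inequality, for $t\ge0$,
\[
D(x,x')\ge t\big(D(x',y)-D(x',y')-D(x,y)+D(x,y')\big)-t^2D(y,y').
\]
Subtract the model, and put $V=W(\cdot,y)-W(\cdot,y')$. We get
\begin{multline}\label{e.CS}
W(x,x')\ge t(V(x')-V(x))-t^2W(y,y')\\-P\big[\Psi(x')-\Psi(x)-t(\Psi(y')-\Psi(y))\big].
\end{multline}
Write $\zeta=t\xi$ with $|\xi|=\frac14$. Take $x'=x+\zeta$ and $y'=y+\xi$, and average over $y\in B_{1/4}$. The linear part of $\Psi$ cancels in the last term, so \eqref{e.fixedxi} gives
\[
W(x,x+\zeta)\ge-C|\zeta|^2\Big(\int_0^1g(x+s\zeta)\,ds+H\Big)-C|P||\hat\phi(x+\zeta)-\hat\phi(x)|^2 .
\]
Together with \eqref{e.g} this proves \eqref{e.lower}.

The infinitesimal form of \eqref{e.CS}, in a direction $v$, is
\[
\pi_u[v]-P[\nabla\Psi\,v]\ge t\,v\cdot\nabla V-t^2W(y,y')-P\big[\nabla\Psi\,v-t(\Psi(y')-\Psi(y))\big].
\]
The same averaging gives, at almost every $x\in B_1$,
\[
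\pi_u[v]-P[\nabla\Psi\,v]\ge-Ct|v|g-Ct^2H-2|P|\,|\nabla\Psi\,v-tM\xi|^2 .
\]
This holds for a countable dense set of $(t,\xi,v)$ outside a single null set, and hence for all of them. We may therefore choose $t$ and $\xi$, depending on $x$ and $v$, so that $tM\xi=\nabla\Psi\,v$. Summing over the columns $v$ of $a(x)^{1/2}$ gives
\[
f\ge-C|\nabla\Psi|\,g-C|\nabla\Psi|^2H .
\]
Thus $\int_{B_{7/8}}f_-\le CH$, by \eqref{e.g}. Now apply Lemma \ref{l.measure}(i) to \eqref{e.W} and integrate in $y$. This bounds $f$ and $\nabla_xW$, and the bound on $\nabla_yW$ follows by symmetry. \qed

\subsection{Proof of Lemma \ref{l.bary}}
For two centers $z,z'$ let
\[
F_{z,z'}(p)=\tfrac12\big(d_Y(p,b(z))^2-d_Y(p,b(z'))^2\big).
\]
By \eqref{e.quad} this function is $d_Y(b(z),b(z'))$-Lipschitz. Adding the inequalities \eqref{e.var} for the two barycenters gives
\begin{equation}\label{e.bb}
d_Y(b(z),b(z'))^2\le\int F_{z,z'}(u)\,(\rho_{\ep,z'}-\rho_{\ep,z}).
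\end{equation}
Since $\rho_{\ep,z'}-\rho_{\ep,z}$ has mean zero, it follows that $b$ is locally Lipschitz.

Fix a countable dense subset $\{p_n\}$ of the range of $u$. At almost every $z$, the map $b$ is metrically differentiable and all the functions $d_Y(p_n,b(\cdot))^2$ are differentiable. Fix such a $z$. The functions $s^{-1}F_{z,z+s\xi}$ are uniformly Lipschitz. Hence, as $s\to0$, they converge on the whole range of $u$ to $\xi\cdot F$, for a map $F$ with values in $\R^d$. The function $\xi\cdot F$ is $\pi_b[\xi]^{1/2}$-Lipschitz, where $\pi_b=\pi_b(z)$. Dividing \eqref{e.bb} by $s^2$ and integrating by parts gives
\begin{equation}\label{e.pib}
\pi_b[\xi]\le\int\rho_{\ep,z}\ \xi\cdot\nabla(\xi\cdot F(u)).
\end{equation}

Write $\pi_b=\sum_i\lambda_i^2\xi_i\otimes\xi_i$, with $\xi_i$ orthonormal and $\lambda_i>0$. The map with components $F_i=\lambda_i^{-1}\xi_i\cdot F$ is $1$-Lipschitz. Also $\xi\cdot F$ differs from $\sum_i\lambda_i(\xi\cdot\xi_i)F_i$ by a constant. Put $m_i=\int\rho_{\ep,z}\nabla(F_i\circ u)$. Then \eqref{e.pib} gives
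\[
\pi_b[\xi]\le\sum_i\lambda_i(\xi\cdot\xi_i)(\xi\cdot m_i)\le\pi_b[\xi]^{1/2}\Big(\sum_i(\xi\cdot m_i)^2\Big)^{1/2}.
\]
So $\pi_b\le\sum_im_i\otimes m_i$. By \eqref{e.S} and \eqref{e.comp},
\[
S(z):\pi_b\le\sum_iS(z)[m_i]\le\int\rho_{\ep,z}\sum_ia[\nabla(F_i\circ u)]\le\int\rho_{\ep,z}\,e_u .
\]
This is the claim. \qed

\subsection{Proof of Lemma \ref{l.chord}}
We use $b$, $S$, $M(z)$ and $\vartheta$ with $\ep=th$. Define
\[
w(z,\xi)=(\det S(z))^{-1/2}\,\big(S(z)^{-1}[\xi]\big)^{-(d+2)/2}.
\]
Computing the covariance of a Gaussian in polar coordinates shows that
\begin{equation}\label{e.w}
\fint w(z,\xi)\,\xi\otimes\xi\,d\xi=\tfrac1dS(z).
\end{equation}
We have $c\le w\le C$. By Lemma \ref{l.S}, $|w-1|\le C(\ep)\delta$ and
\begin{equation}\label{e.wosc}
|w(z,\xi)-w(z',\xi)|^2\le C(\vartheta(z)+\vartheta(z')).
\end{equation}

\emph{One chord.} Fix $\xi$ and $v\in B_h^\xi$, and let $x\in B_s$. Put $\lambda=v\cdot\xi+\ep$. Parametrize the segment from $x_-$ to $x_+$ by arclength, as $z(l)$ with $|l|\le\lambda$. It consists of an inner part, from $z_-=x+v^*$ to $z_+=x+v$, and two end parts of length $\ep$. Let $w(l)=w(z(l),\xi)$ on the inner part, and extend it continuously by constants on the end parts. Let $\omega$ be the harmonic mean of $w(l)$ over $[-\lambda,\lambda]$. It has the stated properties.

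Define a curve $\alpha$ in $Y$ from $u(x_-)$ to $u(x_+)$. It equals $b(z(l))$ on the inner part, and it is a constant speed geodesic on each end part. Define a curve $\beta$ in $\R^d$ in the same way, with $\Psi$ and $\Psi*\rho_\ep$ in place of $u$ and $b$. The Cauchy--Schwarz inequality, and the corresponding identity for the model, read
\begin{align*}
\frac\omega{2\lambda}D(x_-,x_+)&\le\int w|\alpha'|^2\,dl,\\
\frac\omega{2\lambda}P[\Psi(x_+)-\Psi(x_-)]&=\int wP[\beta']\,dl-\int wP[\beta'-c_0/w]\,dl .
\end{align*}
Here $c_0=\frac\omega{2\lambda}(\Psi(x_+)-\Psi(x_-))$ is the vector which minimizes $\int w|\beta'-c_0/w|^2dl$. Comparing it with the vector $w(z_+,\xi)M\xi$, we obtain
\begin{multline}\label{e.onechord}
\frac\omega{2\lambda}W(x_-,x_+)\le\int w\big(|\alpha'|^2-P[\beta']\big)dl\\+C|P|\int\big(|\beta'-M\xi|^2+|w-w(z_+,\xi)|^2\big)dl .
\end{multline}
On the inner part $\beta'-M\xi=(M(z(l))-M)\xi$. On the end parts
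\[
|\beta'-M\xi|=\ep^{-1}|\hat\phi(x_\pm)-\hat\phi*\rho_\ep(z_\pm)| .
\]
By Lemma \ref{l.S} and \eqref{e.wosc}, the integral over $x\in B_s$ of the last term of \eqref{e.onechord} is at most $Ch|P|\tau_{2\ep}$.

\emph{The end parts.} Let $z=z_\pm$, and write $\tilde y=2z-y$. The triangle inequality gives
\[
D(y,\tilde y)\le2d_Y(u(y),b(z))^2+2d_Y(u(\tilde y),b(z))^2 .
\]
Since $\rho$ is even, \eqref{e.var} then yields
\[
d_Y(u(x_\pm),b(z))^2\le\int\big(D(x_\pm,y)-\tfrac14D(y,\tilde y)\big)\rho_{\ep,z}(y)\,dy .
\]
For the model, the right side minus the left side equals
\[
\int P\big[\tfrac12\hat\phi(y)+\tfrac12\hat\phi(\tilde y)-\hat\phi*\rho_\ep(z)\big]\rho_{\ep,z}(y)\,dy\le C|P|\ep^2\vartheta(z).
\]
An end part thus contributes to the first integral in \eqref{e.onechord} at most
\[
\frac C\ep\int\big(|W(x_\pm,y)|+|W(y,\tilde y)|\big)\rho_{\ep,z}(y)\,dy+C\ep|P|\vartheta(z).
\]
The integral of this over $x\in B_s$ is at most $C\ep\,(Z_{2\ep}(s+2h)+|P|\tau_{2\ep})$.

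\emph{The inner part.} Here $|\alpha'|^2-P[\beta']=T(z(l))[\xi]$, where
\[
T(z)=\pi_b(z)-M(z)^TPM(z).
\]
Multiply \eqref{e.onechord} by $2(v\cdot\xi)\eta(x)$, and integrate in $x$ and $v$. A point $x+z$ lies on the inner part exactly when $v-z$ is parallel to $\xi$ and $v\cdot\xi\ge|z\cdot\xi|$. The integral of $2\,v\cdot\xi$ over this interval of $v\in B_h^\xi$ is $k_h(z)$, which does not depend on $\xi$. So the inner parts contribute
\[
\int(\eta*k_h)(z)\,w(z,\xi)\,T(z)[\xi]\,dz .
\]
By \eqref{e.w}, the average of this over $\xi$ is $\frac1d\int(\eta*k_h)\,S:T$. Lemmas \ref{l.bary} and \ref{l.S} give
\[
S:T\le f*\rho_\ep+C|P|\vartheta .
\]
The errors found above acquire a factor at most $Ch^{d+1}$ from the integration in $v$. Collecting the terms gives \eqref{e.chord}. \qed

\subsection{Proof of Corollary \ref{c.diag}}
Let $h\le\frac1{24}$ and $s+3h\le\frac34$. Apply Lemma \ref{l.chord} with $\eta$ the indicator function of $B_{s+h/2}$. The left side of \eqref{e.chord} is the integral of $W$ against a nonnegative density on the pairs $(x_-,x_+)$. Write $\zeta=x_+-x_-$. Polar coordinates in $\zeta$ show two things about this density.
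\begin{itemize}
\item It is at most $Ch^{d-1}|\zeta|^{1-d}$, and it vanishes unless $2th\le|\zeta|\le3h$ and $x_\pm\in B_{s+3h}$.
\item It is at least $c$ when $x_\pm\in B_s$ and $4th\le|\zeta|\le h$. Indeed $v\cdot\xi\ge th$ there, and the part of $v$ orthogonal to $\xi$ can be any vector of length less than $h/2$.
\end{itemize}
We bound $W_-$ and $f$ by Lemma \ref{l.apriori}. The pairs with $|\zeta|<4th$ contribute $(4t)^{d+2}Z_{4th}(s)$ to $Z_h(s)$. With \eqref{e.tauh} we obtain
\[
Z_h(s)\le C_0t\,Z_{4th}(s+3h)+CH+C(t)|\log h|^3|P|\tau ,
\]
where $C_0$ is universal. Fix $t\le\frac18$ with $C_0t\le\frac12$. Iterate along $h_n=(4t)^nh$, starting from $s=\frac12$. The radii stay at most $\frac12+6h\le\frac34$. The quantities $Z_{h_n}(\frac34)$ are bounded in $n$, since $u$ and $\Psi$ are in $H^1$. The remainder therefore tends to zero, and summing the series gives the claim. \qed

\subsection{Proof of Lemma \ref{l.limit}}
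Constants in this proof depend on $d$ and $K$.

\emph{1. Blow-up at the diagonal.} For $m$ a power of $2$ let $p_m(x,\zeta)=m^2W(x,x+\zeta/m)$. By (d), a subsequence converges weakly to a measure $p$ on $B_{1/2}\times\R^d$, with
\[
|p|(B_{1/2}\times B_R)\le KR^{d+2}\quad\hbox{for all }R>0 .
\]
For $0\le\eta\in C_c^\infty(B_{1/2})$ consider the distribution
\[
g(\zeta)=\int\eta(x)\,p(dx,\zeta)-\frac{|\zeta|^2}d\int\eta\,df .
\]
By (a) and symmetry, $\Delta_\zeta p_m\ge2f(x+\zeta/m)$. So $g$ is subharmonic. It satisfies $\fint_{B_R}|g|\le C(\eta)R^2$ for all $R$. Hence its spherical means are nondecreasing and start from zero.

Now use (e) with $h=R/m$, and multiply by $m^{d+2}$. Since $\int_{B_R^\xi}|2v\cdot\xi|^2dv=\int k_R$, the limit is
\[
\fint\int_{B_R^\xi}g\big(2(v\cdot\xi)\xi\big)\,dv\,d\xi\le0 .
\]
To justify the limit, note that $\zeta=2(v\cdot\xi)\xi$ has the density $c|\zeta|^{1-d}(4R^2-|\zeta|^2)_+^{(d-1)/2}$. This is continuous away from the origin. By (d), the region $|\zeta|<r$ contributes $O(r^3)$, uniformly in $m$. The argument of $\eta$ is shifted by $O(1/m)$, which is negligible, again by (d).

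It follows that all the spherical means of $g$ vanish, so $g$ is harmonic. By its growth at zero and at infinity, it is a trace-free quadratic form. Therefore
\[
p=\Pi(x)[\zeta],\qquad\tr\Pi=f,\qquad|\Pi|(B_{1/2})\le C,
\]
for a measure $\Pi$ with values in the symmetric matrices.

\emph{2. The tensor $\Pi$ is subharmonic.} Replace $\zeta$ by $\zeta/m$ in (b), and multiply by $m^2$. In the limit,
\[
-(\zeta\cdot\nabla_x)(\zeta\cdot\nabla_y)W\le\Pi(x)[\zeta]+\Pi(y)[\zeta].
\]
Taking the trace and using (a) gives
\[
\Delta_xW+2\nabla_x\cdot\nabla_yW+\Delta_yW\ge0 .
\]
This says that $p_m$ is subharmonic in $x$. So $\Delta\Pi$ is a nonnegative matrix of measures. In particular $\Pi\in W^{1,1}_{loc}$ and $|\Delta\Pi|\le C\Delta f$.

\emph{3. The oscillation of $\Pi$.} Let $n(r)=r^{2-d}(\Delta f)(B_r)$. The derivative of the spherical mean of $f$ is $c\,n(r)/r$. Hence
\[
\mathcal G\ge c\int_\theta^{1/8}n(r)\frac{dr}r\ge0 ,
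\]
and so $n(r)\le C\mathcal G$ for $\theta\le r\le\frac1{16}$. In $B_{1/16}$, the tensor $\Pi$ is the Newtonian potential of $\Delta\Pi$ plus a harmonic part with $L^1$ norm at most $C$. Let $P^*$ be the mean of $\Pi$ on $B_{6\theta}$. Then
\begin{equation}\label{e.osc}
\begin{aligned}
\fint_{B_{6\theta}}|\Pi-P^*|&\le C\theta\fint_{B_{6\theta}}|\nabla\Pi|\\
&\le C\theta+C\theta\int_{B_{1/16}}\frac{d(\Delta f)(z)}{(\theta+|z|)^{d-1}}\le C(\theta+\mathcal G).
\end{aligned}
\end{equation}

\emph{4. Back to $W$.} Iterating (c) gives $W(x,x+\zeta)\le\frac1m\sum_{i=0}^{m-1}p_m(x+i\zeta/m,\zeta)$. In the limit,
\[
W(x,x+\zeta)\le\int_0^1\Pi(x+s\zeta)[\zeta]\,ds .
\]
Put $V=W-P^*[x-y]$. Integrating over pairs and using \eqref{e.osc}, we find
\begin{equation}\label{e.Vplus}
\iint_{B_{6\theta}^2}V_+\le C\theta^{2d+2}(\theta+\mathcal G).
\end{equation}

For $h<\theta$ let $\Gamma$ be the compactly supported radial solution of $\Delta\Gamma=\rho_{4\theta}-\rho_h$. It is nonnegative and vanishes outside $B_{4\theta}$. It is at least $c\theta^{2-d}$ on $\overline{B_{2\theta}}$, and $\int\Gamma\le C\theta^2$. Let $\eta\in C_c^\infty(B_{2\theta})$ satisfy $0\le\eta\le1$ and equal $1$ on $B_\theta$. Test the equation $\Delta_xV=2\tr(\Pi-P^*)+\mu$ with $\Gamma(x-y)\eta(y)$. By \eqref{e.osc},
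\[
c\,\theta^{2-d}\mu\big(\overline{B_\theta^2}\big)\le\iint V(x,y)\,\eta(y)\,(\rho_{4\theta}-\rho_h)(x-y)+C\theta^{d+2}(\theta+\mathcal G).
\]
By (d), the term with $\rho_h$ tends to zero with $h$. Move the contribution of $V_-$ to the left side, and note that $\rho_{4\theta}(x-y)\ge c\theta^{-d}$ on $B_\theta^2$. The lemma now follows from \eqref{e.Vplus}. \qed

\subsection{Proof of Proposition \ref{p.step}}
Let $K$ be the constant in Corollary \ref{c.diag}, and let $C_1$ be given by Lemma \ref{l.limit}. Put $\gamma=1/C_1$. Fix a power of two $\theta\le2^{-8}$ with $\theta<\gamma/2$.

Suppose that no choice of $\delta_0$ and $C$ works. Then there are media with $\delta_n\to0$, targets $Y_n$, maps $u_n$ and matrices $P_n$ such that
\begin{equation}\label{e.contra}
\cL_\theta(P')+\tfrac\gamma2X_1(P_n)>\cL_1(P_n)+n|P_n|\tau^{(n)}\quad\hbox{for all }P' .
\end{equation}
Here $\tau^{(n)}$ is the value of $\tau$ for the $n$-th medium. Put
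\[
N_n=X_1(P_n)+n|P_n|\tau^{(n)} .
\]
If $N_n=0$, then $W_n$ and the measures $\mu_{n,y}$ vanish, and so does $f_n$ by \eqref{e.W}. The choice $P'=P_n$ then contradicts \eqref{e.contra}. So $N_n>0$. Also $H_n\le N_n$ and $|P_n|\tau^{(n)}/N_n\to0$.

By Lemma \ref{l.apriori} we can pass to a subsequence along which
\[
W_n/N_n\to W\ \hbox{ in }L^1(B_{3/4}^2),\qquad f_n/N_n\rightharpoonup f,\qquad\mu_{n,y}(dx)\,dy/N_n\rightharpoonup\mu ,
\]
the last two as measures. We check the hypotheses of Lemma \ref{l.limit}.

For (a), integrate \eqref{e.W} against a test function of $y$ and apply Lemma \ref{l.measure}(ii).

The inequalities (b) and (c) hold for $D_n$, by the quadrilateral and triangle inequalities. For the model, the differences between their two sides are
\[
P_n[\hat\phi(x+\zeta)-\hat\phi(x)-\hat\phi(y+\zeta)+\hat\phi(y)]\quad\hbox{and}\quad P_n[\hat\phi(x)-2\hat\phi(x+\zeta)+\hat\phi(x+2\zeta)] .
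\]
These are $o(N_n)$ in $L^1$, by \eqref{e.tauh}. So (b) and (c) hold for $W$.

Property (d) follows from Corollary \ref{c.diag} at each fixed $h$.

For (e), divide \eqref{e.chord} by $N_n$, and let $n\to\infty$ with $t$ and $h$ fixed. The density of the pairs is bounded and $\omega\to1$ uniformly, so we can pass to the limit. Then let $t\to0$. By (d) the error $tZ_{2th}$ tends to zero. Also by (d), the function $|W(x,y)||x-y|^{1-d}$ is integrable, so the left side converges by dominated convergence.

Let $P^*$ and $\mathcal G$ be given by Lemma \ref{l.limit}, and take $P'=P_n+N_nP^*$. Then \eqref{e.contra} implies
\[
\frac\gamma2<\int\rho_{\theta/4}\,(\id-A_n):P^*+\int(\rho_{\theta/4}-\rho_{1/4})\frac{f_n}{N_n}+\gamma\,\frac{X_\theta(P')}{N_n}.
\]
The first term tends to zero by \eqref{e.Aweak}, and the second tends to $-\mathcal G$. Since $\Psi_n\to x$ in $L^2$, the upper limit of the third is at most $\gamma C_1(\theta+\mathcal G)=\theta+\mathcal G$. We conclude that $\gamma/2\le\theta$, a contradiction. \qed

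\section{Proofs of the main theorems}\label{s.final}

\subsection{Proof of Theorem \ref{t.main}}
By Theorem \ref{t.GNO} and Lemma \ref{l.square}, almost surely $\delta(r)\to0$ and $\sum_{k\ge0}\tau(2^k)<\infty$. Let $r_*\ge1$ be the smallest power of $2$ for which the hypotheses of Theorem \ref{t.det} hold. It is almost surely finite, and it depends only on the medium. Theorem \ref{t.det} gives the result. \qed

\subsection{Proof of Theorem \ref{t.liouville}}
By \eqref{e.cacc} there are radii $R_n\to\infty$ with $\limsup_n\fint_{B_{R_n}}|\nabla u|^2\le C\ell$. If $\ell=0$, then Theorem \ref{t.main}(i) shows that $|\nabla u|=0$ on every ball. So $u$ is constant.

If $\ell<\infty$, then Theorem \ref{t.main}(ii) gives $\sum_{2^k\ge r_*}\Exc(u,2^k)<\infty$. Let $P_k$ attain the minimum in $\Exc(u,2^k)$. By \eqref{e.nondeg} at the scale $2^k$,
\[
|P_{k+1}-P_k|\le C\big(\Exc(u,2^k)+\Exc(u,2^{k+1})\big).
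\]
Hence $P_k$ converges to a matrix $P$. Since $\delta(r)\to0$, we may replace $P_k[\Psi(x)-\Psi(y)]$ by $P[x-y]$ in the limit. This gives the claimed convergence along dyadic radii, and hence along all radii. Finally $P\ge0$, because $d_Y^2\ge0$. \qed

\appendix
\section{Proof of Lemma \ref{l.measure}}\label{s.app}

We use the De Giorgi--Nash--Moser estimates and the Green function bounds of \cite{LSW}. Write $G_t\nu$ for the Green potential of $\nu$ for $-L$ in $B_t$.

(i) Fix $s<s_1<s_2<s_3<s'$, and let $N=\|g\|_{L^1(B_{s'})}+\nu_-(B_{s'})$. The function $g_1=g-G_{s_3}\nu_-$ is $L$-subharmonic, with $L^1$ norm at most $CN$. Hence $g_1\le CN$ in $B_{s_2}$. The nonnegative superharmonic function $CN-g_1$ dominates $G_{s_2}\nu_+$, which is at least $c\,\nu_+(B_{s_1})$ on $B_{s_1}$. Integrating gives $|\nu|(B_{s_1})\le CN$.

The function $g+G_{s_1}\nu$ is $L$-harmonic in $B_{s_1}$, with $L^1$ norm at most $CN$. So its gradient has $L^2(B_s)$ norm at most $CN$. It remains to show that the Green function $G$ of $B_{s_1}$ satisfies
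\[
\int_{B_s}|\nabla_xG(x,y)|\,(1+|\nabla\Psi(x)|)\,dx\le C .
\]
Consider the part of $B_s$ where $t\le|x-y|\le2t$. By Caccioppoli's inequality, the $L^2$ norm of $\nabla_xG$ there is at most $Ct^{1-d/2}(1+|\log t|)$. By the H\"older estimate for $\Psi$, the $L^2$ norm of $1+|\nabla\Psi|$ there is at most $Ct^{d/2-1+\alpha}$, with $\alpha>0$ universal. The product is summable over dyadic $t$.

(ii) Since $\delta_n\to0$, the fields $\nabla\Psi_{n,j}$ and $a_n\nabla\Psi_{n,j}$ both converge weakly to $e_j$ in $L^2_{loc}(B_1)$. So $a_n$ $G$-converges to the identity, see \cite[Chapter 5]{JKO}. Let $\eta\in C_c^\infty(B_s)$, and solve $L_n\eta_n=\Delta\eta$ with $\eta_n\in H^1_0(B_s)$. By $G$-convergence and the global H\"older estimate, $\eta_n\to\eta$ uniformly.

Put $\nu_n=L_ng_n$. The functions $h_n=g_n+G_s\nu_n$ are $L_n$-harmonic and bounded in $L^1$. Along a subsequence they converge locally uniformly to a harmonic function. Therefore
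\[
\int g_n\Delta\eta=\int h_n\Delta\eta+\int\eta_n\,d\nu_n\longrightarrow\int\eta\,d\nu ,
\]
which is the claim. \qed

\end{document}
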